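\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\calB}{\mathcal B}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Nonvanishing of higher homotopy groups]{Nonvanishing of the Higher Homotopy Groups of Spheres and Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every sphere of dimension at least $2$, and more generally every simply connected finite complex with nontrivial reduced rational homology, has only finitely many trivial homotopy groups. In fact its $n$-th homotopy group has an element of finite order at least $\exp(cn^{1/5})$ for every large $n$. In particular, the order of the fixed set of the pure braid group action on Wu's group $G(n)$ tends to infinity.
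\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with lower bounds for homotopy groups which hold in every sufficiently high dimension. Our starting point is Wu's description of the homotopy groups of the $3$-sphere.

Let $G(n)$ be the quotient of the free group on $x_1,\dots,x_n$ by the product $x_1\cdots x_n$ and by all words that become trivial whenever any one generator is set equal to $1$. The Artin action of the braid group $B_n$ on the free group descends to $G(n)$. Let $K_n$ be the pure braid group.

\begin{thm}[\cite{Wu1,Wu2}]\label{thm1.1}
For $n\geq4$, the center of $G(n)$ is isomorphic to $\pi_n(S^3)$ and equals the fixed set of $K_n$. The fixed set of $B_n$ consists of the central elements of order at most $2$.
\end{thm}

One would like to know how large this fixed set is. It is never trivial, by results of Curtis~\cite{Curtis}, Gray~\cite{Gray} and Ivanov, Mikhailov and Wu~\cite{IMW}. The groups $\pi_n(S^4)$ for $n\geq4$ and $\pi_n(S^5)$ for $n\geq5$ are also nontrivial~\cite{Curtis,Mahowald,Mori}. These results rest on families related to the image of $J$. On higher spheres trivial groups do occur, for example $\pi_{k+4}(S^k)=0$ for $k\geq6$, and the question is whether they eventually stop occurring. For a general simply connected finite complex with nontrivial reduced mod~$p$ homology, Serre~\cite{Serre2} (at $p=2$) and McGibbon and Neisendorfer~\cite{MN} showed that infinitely many homotopy groups have $p$-torsion. We prove the following.

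\begin{thm}\label{thm1.2}
There are constants $c>0$ and $n_0$ such that, for all $n\geq n_0$ and all $k\geq2$,
\begin{enumerate}
\item[1)] $\pi_{n+k}(S^k)$ has $p$-torsion for at least $cn^{1/5}/\log n$ primes $p\geq cn^{1/5}$;
\item[2)] $\pi_{n+k}(S^k)$ has an element of finite order at least $\exp(cn^{1/5})$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm1.3}
Let $X$ be a simply connected finite complex with $\tilde H_*(X;\Q)\neq0$. Then $\pi_n(X)$ has an element of finite order at least $\exp(cn^{1/5})$ for all sufficiently large $n$, where $c>0$ is an absolute constant. In particular, a simply connected closed manifold of positive dimension has only finitely many trivial homotopy groups.
\end{thm}

\begin{cor}
For all large $n$, the fixed set of $K_n$ on $G(n)$ contains a cyclic group of order at least $\exp(cn^{1/5})$.
\end{cor}

The constant $n_0$ is large and we do not estimate it. Our method says nothing about the prime $2$. Thus it does not settle the conjecture of~\cite{IMW} that $\pi_n(S^3)$ has $2$-torsion for $n>10$, which by Theorem~\ref{thm1.1} concerns the fixed set of $B_n$. The stable form of the nonvanishing question, to which Theorem~\ref{thm1.2} applies on taking $k$ large, is discussed in~\cite{BHHM,Burklund}.

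The idea is to let the prime depend on $n$. At a large prime $p$ we construct a family of elements on $S^{2p-1}$ with five independent parameters, each ranging over an interval of length proportional to $p$. It meets a positive proportion of the even stems of size about $p^5$. Its Adams--Novikov filtration is less than $2p-1$, so no differential can hit it. An equidistribution argument then finds many suitable primes for each $n$. The algebraic tools are filtrations of the cobar complex of the kind introduced by May and Ravenel~\cite{Ravenel}. The choice of classes was suggested by the role of the $b_{i,j}$ in the work of Mahowald, Ravenel and Shick~\cite{MRS}. Equidistribution results of the type we need appear in~\cite{Sander,MRSTT}.

The plan is as follows. In section~\ref{section2} we work in the Adams--Novikov $E_2$-term. Theorem~\ref{thm2.5} shows that certain products are nonzero, and Proposition~\ref{prop2.8} controls the possible targets of differentials. In section~\ref{section3} we realize the products on spheres (Theorem~\ref{thm3.4} and Lemma~\ref{lem3.5}), choose the primes (Lemma~\ref{lem3.6}), and deduce Theorems~\ref{thm1.2} and~\ref{thm1.3}.

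\section{Products in the Adams--Novikov $E_2$-term}\label{section2}

\subsection{Cochains and weights}
Throughout, $p$ is a sufficiently large prime and $q=2p-2$. All constants, including those implied by $O(\ )$, are independent of $p$. Internal degrees are measured in units of $q$, so $v_i$ and $t_i$ have degree $1+p+\dots+p^{i-1}$. We write $H^{s,t}(-)$ for $\Ext^{s,qt}_{BP_*BP}(BP_*,-)$, and put
$$
L=BP_*/(p,v_1),\qquad L_r=L/(v_2^r).
$$
Their cobar complexes are cosimplicial commutative rings. Let
$$
\gamma(x_1,\dots,x_r)=\big((x_1+\dots+x_r)^p-x_1^p-\dots-x_r^p\big)/p\in\Z[x_1,\dots,x_r].
$$
Over $L$ we have $dv_3=v_2t_1^{p^2}-v_2^pt_1$. Over $L_p$ we have the following formulas~\cite[\S4.3]{Ravenel}:
\begin{equation}\label{eq:d}
\begin{aligned}
dv_3&=v_2t_1^{p^2},\qquad dv_4=v_2t_2^{p^2}+v_3t_1^{p^3}-v_3^pt_1,\qquad dt_2=-t_1\otimes t_1^p,\\
dt_3&=-t_1\otimes t_2^p-t_2\otimes t_1^{p^2}+v_2\gamma(t_1^p\otimes1,1\otimes t_1^p),\\
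dt_4&=-\textstyle\sum_{0<i<4}t_i\otimes t_{4-i}^{p^i}
+v_2\gamma(t_2^p\otimes1,t_1^p\otimes t_1^{p^2},1\otimes t_2^p)\\
&\qquad+v_3\gamma(t_1^{p^2}\otimes1,1\otimes t_1^{p^2}).
\end{aligned}
\end{equation}
For a cochain $x$ with cofaces $\partial^ix$, define $\calB x=\gamma(\partial^0x,-\partial^1x,\partial^2x,\dots)$.

\begin{lem}\label{lem2.1}
We have $d\calB x=-\calB dx$ and $\calB(v_2x)=v_2^p\calB x$. On cocycles, $\calB$ is additive up to coboundaries.
\end{lem}
\begin{proof}
The second formula is clear. In the cosimplicial ring of Witt vectors of length two,
\begin{equation}\label{eq:witt}
[x_1]+\dots+[x_r]=[x_1+\dots+x_r]-V\gamma(x_1,\dots,x_r).
\end{equation}
Thus $d[x]=[dx]-V\calB x$. Applying $d$ to this equation gives the first formula, and applying $d$ to \eqref{eq:witt} gives additivity.
\end{proof}

Let $h_{ij}$ and $b_{ij}$ be the symbols of $t_i^{p^j}$ and $\calB(t_i^{p^j})$. In a polynomial Hopf algebra on primitive generators, $\calB$ induces, up to sign, the Frobenius followed by the Bockstein. Hence in that case
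\begin{equation}\label{eq:cartan}
\calB(h_{ij}h_{kl})=\pm(b_{ij}h_{k,l+1}-h_{i,j+1}b_{kl}).
\end{equation}

We will use the cocycles
\begin{gather*}
A=v_3^p,\qquad b=\calB(t_1^{p^2}),\qquad \kappa=\gamma(v_3,v_2t_1^{p^2}),\\
g_0=2t_1\otimes t_2+t_1^2\otimes t_1^p,\qquad k_0=2t_2\otimes t_1^p+t_1\otimes t_1^{2p}
\end{gather*}
over $L_p$, together with $\alpha_1=h_{10}$, $\beta_1=-b_{10}$ and $\Theta=\alpha_1k_0$. To see that $\kappa$ is a cocycle, lift it to $\tilde\kappa=\gamma(v_3,v_2t_1^{p^2},-v_2^pt_1)$ over $L$. By \eqref{eq:witt},
$d[v_3]=[v_2t_1^{p^2}]-[v_2^pt_1]+V\tilde\kappa$, and so $d\tilde\kappa=v_2^pb-v_2^{p^2}\calB t_1$. Let $\delta$ be the derivation of $H^*(L_p)$ given by the $v_2^p$-Bockstein. We have shown that
\begin{equation}\label{eq:kappa}
\delta\kappa=b.
\end{equation}

Suppose that integer weights $\|v_i\|$ and $\|t_i^{p^j}\|$ are given, with $\|t_i^{p^{j+1}}\|\leq p\|t_i^{p^j}\|$. The weight of a monomial is found by expanding the exponents of the $t_i$ in base $p$ and adding the weights of all factors. The weight of a cochain is the largest weight of its terms. Assume that $d$ lowers the weight of each $v_i$ and each $t_i^{p^j}$ (as a $0$- or $1$-cochain). Then there is a multiplicative spectral sequence
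$$
E_1=L_r\otimes E(h_{ij})\otimes\F_p[b_{ij}]\Longrightarrow H^*(L_r),
$$
finite in each bidegree, whose $m$-th differential $d_m$ lowers weight by $m$. We call $\|x\|-\|dx\|$ the \emph{drop} of a cochain $x$. By Lemma~\ref{lem2.1}, the cochain $\calB(t_i^{p^j})$ represents $b_{ij}$, and its drop is at least $p$ times that of $t_i^{p^j}$.

The cobar complex of the Hopf algebra $P=\F_p[t_1,t_2]$ maps to that of $L$. In degrees below $p^2$ the $E_1$-term for $P$ is $E(h_{10},h_{20},h_{11})\otimes\F_p[b_{10}]$. Comparing degrees there gives
\begin{equation}\label{eq:theta}
\Theta=g_0h_{11},\qquad g_0k_0=0.
\end{equation}

A generator of degree less than $p^4$ has degree $a_0+a_1p+a_2p^2+a_3p^3$ with \emph{digits} $a_i\in\{0,1\}$. We treat $A$ and $\kappa$ as generators, and extend the digits additively to monomials. For a monomial of cohomological degree $s$, put
$$
\phi=s+2a_0-2a_1-2a_3.
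$$
Then $\phi$ vanishes on $v_2,v_3,b_{10},b_{20},b_{12}$, and it has the following values:
$$
\begin{array}{c|ccccccccccc}
&A&b_{11}&b_{30}&h_{10}&h_{20}&h_{11}&h_{21}&h_{12}&h_{13}&h_{31}&\kappa\\ \hline
\phi&-4&2&-2&3&1&-1&-1&1&-1&-3&-3
\end{array}
$$
Let $\calH$ be the cohomology of $E(h_{10},h_{20},h_{11})$ with $dh_{20}=-h_{10}h_{11}$. It has a basis represented by the cocycles $1,h_{10},h_{11},g_0,k_0,\Theta$, on which $\phi$ equals $0,3,-1,4,0,3$.

\subsection{Nontriviality of products}
In this subsection the coefficients are $L_p$ and all degrees are less than $p^4/2$. The generators of $E_1$ in this range are $v_2,v_3,v_4$, the $h_{ij}$ with $i+j\leq4$, and the $b_{ij}$ with $i+j\leq3$. We use the weights
\begin{gather*}
\|t_1^{p^j}\|=2,\quad \|t_2^{p^j}\|=8,\quad \|t_3\|=12,\quad \|t_3^p\|=5p,\quad \|t_4\|=6p+12,\\
\|v_2\|=11-2p,\quad \|v_3\|=14-2p,\quad \|v_4\|=20-2p.
\end{gather*}
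By \eqref{eq:d} they are admissible, and the nonzero values of $d_1$ on generators are
\begin{equation}\label{eq:d1}
v_3\mapsto v_2h_{12},\quad v_4\mapsto v_2h_{22},\quad h_{30}\mapsto v_2b_{11},\quad h_{40}\mapsto v_2b_{21}.
\end{equation}

\begin{lem}\label{lem2.2}
There is a constant $K_0$ with the following property. Let $\sigma\geq1$, $s\leq\sigma$ and $t=N(p+1)+\sum_{i=0}^3a_ip^i$, where $|a_i|\leq\sigma$ and $K_0\sigma\leq N\leq p-K_0\sigma$. Then in every monomial of $E_1^{s,t}$ the exponent of $v_2$ is $N+O(\sigma)$ and that of $v_4$ is $O(\sigma)$. The implied constants do not depend on $K_0$.
\end{lem}
\begin{proof}
Let $j$ be the exponent of $v_2$, and let $pz_1+z_0$, with $0\leq z_0<p$, be that of $v_3$. Since $s\leq\sigma$ and $t=O(\sigma p^3)$, the number $z_1$ and the exponents of the remaining generators are $O(\sigma)$. Multiplying the degree equation by $p-1$, we get
$$
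(j-N)(p^2-1)+z_0(p^3-1)=e_0+e_1p+\dots+e_4p^4,\qquad e_i=O(\sigma).
$$
So $(j-N-e_2)p^2\equiv j-N+z_0+e_0+e_1p \pmod{p^3}$. If $K_0$ is large, the right side has absolute value less than $p^2$. It is then zero, and $j\equiv N+e_2\pmod p$. Since $0\leq j<p$, we have $j=N+e_2$.
\end{proof}

Call these bidegrees \emph{interior}. Taking $K_0$ large, we may calculate in them as though $v_2$ were invertible, keeping only the monomials whose $v_2$-exponent is $N+O(\sigma)$. Any cochain representing a generator may be multiplied by a bounded power of $v_2$. The leading term of $\kappa$ is $v_2v_3^{p-1}h_{12}$. So by \eqref{eq:d1},
$$
E_2=\F_p[v_2^{\pm1},A,b_{10},b_{20},b_{30},b_{12}]\otimes E(\kappa,h_{10},h_{20},h_{11},h_{21},h_{31},h_{13})
$$
in interior bidegrees. The digits of a monomial in $E_2$ are determined by its degree, because apart from the factor $v_2^N$ all exponents are $O(\sigma)$.

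Consider the cochains
$$
z=v_2t_2^p-t_1^p\cup v_3,\qquad z'=v_2t_3^p-t_1^p\cup v_4+A(t_2-t_1^{p+1}).
$$
Their leading terms are $v_2h_{21}$ and $v_2h_{31}$. By \eqref{eq:d}, $dz=0$ and $dz'=-z\cup t_1^{p^3}$. Thus $z'$ has drop $5p-10$, and
\begin{equation}\label{eq:zz}
z\cup z'+\tfrac12z^2\cup t_1^{p^3}
\end{equation}
is a cocycle with leading term $v_2^2h_{21}h_{31}$. The cochains $\calB t_2$ and $\calB t_3$ have drop at least $p$, and the remaining generators other than $h_{20}$ are cocycles. Therefore the next differential is $d_4h_{20}=-h_{10}h_{11}$, and
\begin{equation}\label{eq:E5}
E_5=\calH\otimes\F_p[v_2^{\pm1},A,b_{10},b_{20},b_{30},b_{12}]\otimes E(\kappa,h_{21},h_{31},h_{13}).
\end{equation}

\begin{lem}\label{lem2.3}
For some constant $c_0$, there is a class $w\in H^2(L_p)$ with leading term $v_2^{c_0}b_{20}$.
\end{lem}
\begin{proof}
Take $c_0$ so large that the bidegree of $v_2^{c_0}b_{20}$ and its neighbors are interior. A target of a differential on this element of $E_5$ has $a_3=0$ and $\phi=1$. A monomial with $a_3=0$ involves only $\calH$, $h_{21}$, $v_2$, $b_{10}$ and $b_{20}$, so its value of $\phi$ lies in $\{-2,-1,0,2,3,4\}$. Hence there is no target.
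\end{proof}

Now every generator in \eqref{eq:E5} other than $b_{30}$ and $h_{31}$ is represented by a cocycle.

\begin{lem}\label{lem2.4}
For a large constant $N$, the element $v_2^Nb_{30}$ survives to $E_{4p-2}$, and its differential is a nonzero multiple of $v_2^Nb_{20}h_{13}$.
\end{lem}
\begin{proof}
Let $y=t_1\otimes t_2^p+t_2\otimes t_1^{p^2}$, which is a cocycle of $P$. Over $L_p$ it is cohomologous to $v_2$ times a cocycle, by \eqref{eq:d}. So $\calB y$ is a coboundary over $L_p$, by Lemma~\ref{lem2.1}.

We examine $\calB y$ over $P$. Its degree is $p^3+p^2+p$. In this degree the $E_1$-term for $P$ has the monomials $h_{11}h_{22}$ and $h_{21}h_{13}$ for $s=2$, and
$$
b_{20}h_{13},\quad h_{11}b_{21},\quad b_{10}h_{22},\quad h_{21}b_{12},\quad h_{11}h_{12}h_{13}
$$
for $s=3$. First filter by the exponent of $t_2$. By \eqref{eq:cartan}, the leading term of $\calB y$ is then $\pm(b_{10}h_{22}-h_{11}b_{21})$. No monomial with $s=2$ has a larger exponent of $t_2$. Hence $\calB y$ is nonzero in $H^3(P)$.

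Return to the weights of this subsection. The monomials $b_{10}h_{22}$ and $h_{21}b_{12}$ have independent images under $d_4$, and $h_{11}h_{12}h_{13}$ is a $d_4$-boundary. By Lemma~\ref{lem2.1} and \eqref{eq:cartan}, $b_{21}$ has differential $\pm(b_{11}h_{13}-h_{12}b_{12})$. So $h_{11}b_{21}$ has the nonzero differential $\pm h_{11}b_{11}h_{13}$. It follows that the class of $\calB y$ has leading term $\lambda b_{20}h_{13}+\lambda'h_{11}b_{21}$ with $\lambda\neq0$.

Map to $L_p$ and multiply by $v_2^N$. In \eqref{eq:E5} this leading term becomes $\lambda v_2^Nb_{20}h_{13}$, which must therefore be hit by a differential. Apart from $v_2^Nb_{30}$, the monomials of \eqref{eq:E5} in the source bidegree involve neither $b_{30}$ nor $h_{31}$, and so are permanent cycles. The assertion follows, since $\|b_{30}\|=12p$ and $\|b_{20}h_{13}\|=8p+2$.
\end{proof}

\begin{thm}\label{thm2.5}
There are constants $\epsilon>0$ and $K$ such that
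$$
\Theta\,\kappa\,v_2^{N-c_0l}\beta_1^kw^lb^mA^i\neq0\quad\text{in }H^*(L_p)
$$
whenever $p/2\leq N\leq0.95p$, $\ 0\leq k,l,m,i\leq\epsilon p$ and $l\geq i+K$.
\end{thm}
\begin{proof}
For small $\epsilon$, the bidegree of the product and its neighbors are interior. The product is detected by
$$
x=\pm\Theta\kappa v_2^Nb_{10}^kb_{20}^lb_{12}^mA^i\in E_5.
$$
By Lemma~\ref{lem2.4}, and since $5p-10>4p-2$, the next differential is $d_{4p-2}$. It is the derivation which sends $b_{30}$ to a nonzero multiple of $b_{20}h_{13}$ and kills the other generators.

Consider a monomial in these bidegrees which contains $A^{i'}b_{30}^yb_{20}^{l'}$. Comparing $\phi$ and the digit $a_2$ with those of $x$ gives
$$
y+2i'=2i+O(1),\qquad l'+y+i'=l+i+O(1).
$$
Thus $l'\geq l-i-O(1)>0$ if $K$ is large. Also $y<p-1$. Hence $E_{4p-1}$ has a basis consisting of the monomials which involve neither $b_{30}$ nor $h_{13}$, and $x$ is one of them.

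A class hitting $x$ at a later stage has $\phi\equiv\phi(x)-1\equiv3\pmod4$. On $\calH$ we have $\phi\equiv0$ or $3$, while $\phi(h_{31})\equiv\phi(\kappa)\equiv1$ and $\phi\equiv0$ on the remaining polynomial generators. So a basis monomial with $\phi\equiv3$ which contains $h_{31}$ also contains $h_{21}$. By \eqref{eq:zz}, every basis monomial with $\phi\equiv3$ is represented by a cocycle. Therefore $x$ is never hit.
\end{proof}

\subsection{Two identities}
From now on, let $\rho=\lfloor p/10\rfloor$.

\begin{lem}\label{lem2.6}
We have $k_0\beta_1^\rho\kappa=0$ in $H^*(L_\rho)$.
\end{lem}
\begin{proof}
Let $U$ and $U'$ be the $P$-comodules with bases $\{1,u\}$ and $\{1,u'\}$, where $du=t_1^{p^2}$ and $du'=t_1^p$. Applying $\calB$ to the formula for $dt_2$ gives $b_{10}h_{12}=h_{11}b_{11}$ in $H^*(P)$, by \eqref{eq:cartan}. The right side vanishes in $H^*(P;U')$. So the image of $\beta_1$ in $H^2(P;U')$ extends to an element of $\Ext_P^2(U,U')$. Since $\rho<p$, its $\rho$-th tensor power gives an element of $\Ext^{2\rho}_P(\Sym^\rho U,\Sym^\rho U')$ which extends $\beta_1^\rho$.

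The class $k_0$ extends to $\Ext_P^2(\Sym^\rho U',\F_p)$. Indeed, the obstructions lie in $H^{3,(2+j)p+1}(P)$ for $1\leq j\leq\rho$, and $E_1$ is zero in these bidegrees. Composing, we obtain an element of $\Ext_P^{2\rho+2}(\Sym^\rho U,\F_p)$ whose restriction to the bottom class $1$ is $k_0\beta_1^\rho$.

It therefore suffices to show that $\kappa$ vanishes in $H^1(L_\rho\otimes\Sym^\rho U)$. Identify $\Sym^\rho U$ with the polynomials in $u$ of degree at most $\rho$, and put
$$
\xi=\sum_{0<j<\rho}v_2^jv_3^{p-j}u^j/j=-v_3^p\log(1-v_2u/v_3)\pmod{v_2^\rho}.
$$
Write $T=t_1^{p^2}$. The two cofaces differ by the substitution $v_3\mapsto v_3+v_2T$, $u\mapsto u+T$. It fixes $v_3^p$ and divides $1-v_2u/v_3$ by $1+v_2T/v_3$. Hence $d\xi=v_3^p\log(1+v_2T/v_3)$. This is $\kappa$, because $\binom pj/p\equiv(-1)^{j-1}/j\pmod p$.
\end{proof}

Let $\partial_1\colon H^*(L)\to H^*(BP_*/p)$ and $\partial_0\colon H^*(BP_*/p)\to H^*(BP_*)$ be the connecting homomorphisms, and put $\Delta=\partial_0\partial_1$. Recall that $\beta_s=\partial_0\beta_s'$, where $\beta_s'=\partial_1(v_2^s)$. In $H^*(L)$ we have $\beta_s'=sv_2^{s-1}h_{11}$. Applying $\partial_0$ to $\beta_2'=2v_2t_1^p+v_1t_1^{2p}+\cdots$ shows that $\beta_2=2v_2\beta_1+k_0$ there.

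\begin{lem}\label{lem2.7}
For $W\in H^*(L)$, we have $\Theta\,\Delta(k_0W)=-2\beta_1^2\Theta W$ in $H^*(L)$.
\end{lem}
\begin{proof}
Since $\partial_1$ is linear over $H^*(BP_*/p)$, we have $2\beta_1'\partial_1(v_2W)=\beta_2'\partial_1W$. Apply the mod~$p$ Bockstein and reduce modulo $v_1$. The reduction $\delta_1$ of $\partial_1$ is a derivation, so we obtain
$$
2\beta_1h_{11}W-k_0\delta_1W=2h_{11}\big(\Delta(v_2W)-v_2\Delta W\big).
$$
Multiplying by $g_0$ and using \eqref{eq:theta} gives $\Theta(\Delta(v_2W)-v_2\Delta W)=\beta_1\Theta W$. Now $\Delta(k_0W)=\beta_2\Delta W-2\beta_1\Delta(v_2W)$ and $\Theta k_0=0$, whence the formula.
\end{proof}

\subsection{Classes of high filtration}
Let $\calM^{s,t}$ be the cohomology of the mapping cone of multiplication by $\beta_1^\rho$ on the cobar complex of $L_\rho$. For any admissible weights, its $E_1$-term is that of $L_\rho$ modulo $b_{10}^\rho$. Every $h_{ij}$ or $b_{ij}$ other than $h_{10},h_{20},h_{11},b_{10}$ has degree at least $p^2$. Therefore
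\begin{equation}\label{eq:line}
\calM^{s,t}=0\quad\text{if}\quad s>2\rho+1+2t/p^2.
\end{equation}

\begin{prop}\label{prop2.8}
There is a constant $c_1$ such that $(v_2\beta_1)^{c_1}$ annihilates both $\calM^{2p+1,\,p^3+1}$ and $\calM^{2p-1,\,p^3+p^2+p+1}$.
\end{prop}
\begin{proof}
We now use the weights
$$
\|t_1\|=0,\quad\|t_2\|=2,\quad\|t_3\|=4p+1,\quad\|v_2\|=4p,\quad\|v_3\|=7p,
$$
with $\|t_i^{p^j}\|=p^j\|t_i\|$ and with sufficiently large weights on the other generators. Put $\mu=v_2b_{10}$.

Consider a monomial with $s=2p+O(1)$ and $t=p^3+a_2p^2+a_1p+a_0$, where $a_i=O(1)$. Its exponent of $b_{10}$ is less than $\rho$, so it has at least $0.8p$ other factors $b_{ij}$. Hence it has no factor of degree at least $p^3$. It is therefore
$$
v_2^jv_3^zb_{10}^xb_{20}^yb_{11}^u
$$
times an element of $E(h_{10},h_{20},h_{30},h_{11},h_{21},h_{12})$, with $x+y+u=p+O(1)$. The size of $t$ gives $z\leq x+O(1)$, so $j+z<p/4$. Reducing $t$ modulo $p$ now gives $j+z=O(1)$. Then $y+u=p+O(1)$ and $x=O(1)$. Reducing modulo $p^2$ gives $y=O(1)$ or $y=p+O(1)$.

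Thus the monomial is $b_{20}^p$ (first type) or $b_{11}^p$ (second type) times a Laurent monomial with bounded exponents. Give $b_{20}^p$ and $b_{11}^p$ the digits of their degrees $p^3+p^2$ and $p^3$. Then the digits of the monomial are determined by $t$.

Let $w_0=2p^2+4p$. In the two given bidegrees all weights are at most $w_0+O(p)$. Now allow negative powers of $v_2$ and $b_{10}$. With $s$ and the digits fixed, the value of $\phi$ restricts $u$ to a bounded set. There are then boundedly many monomials of the second type. There are boundedly many of the first type for each $z$, and their weight is $w_0+zp+O(p)$. So only boundedly many monomials have weight at most $w_0+O(p)$, and a bounded power $\mu^{c_1}$ clears their denominators. After multiplication by $\mu^{c_1}$, we may therefore compute the pages up to $E_{2p+1}$, in this range of weights, with $v_2$ and $b_{10}$ inverted.

The differential $d_1h_{30}=v_2b_{11}$ removes all monomials of the second type, and removes $h_{30}$ and $b_{11}$ from those of the first type. Next comes $d_2h_{20}=-h_{10}h_{11}$. By \eqref{eq:d} and \eqref{eq:cartan}, the following differential is
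$$
d_{2p}b_{20}=\pm b_{10}h_{12},\qquad d_{2p}h_{21}=\pm h_{11}h_{12}.
$$
The generator $v_3$ has drop $3p$ and is still a cycle. Filtering by the exponent of $h_{21}$, we see that $E_{2p+1}$ is bounded above, in each bidegree and weight, by
\begin{equation}\label{eq:upper}
\calH\otimes E(h_{21})\otimes\F_p[v_2^{\pm1},b_{10}^{\pm1},v_3]\otimes\F_p\{b_{20}^p,\ b_{20}^{p-1}h_{12}\}.
\end{equation}
Every monomial of \eqref{eq:upper} has $a_2\geq1$. The first of our two groups has $a_2=0$, so it is annihilated.

The second group has $a_2=1$, which excludes $v_3$ and $h_{21}$ from \eqref{eq:upper}. Comparing $\phi$ leaves only $\mu^{c_1}\cdot v_2b_{10}^{-1}h_{11}b_{20}^p$, whose second factor has weight $w_0$. It remains to show that every class in the second group has weight less than $w_0$.

Monomials of the second type have weight $O(p)$. Solving the equations for $s,a_0,a_1,a_2$ gives six monomials of the first type in this bidegree. Three of them, namely
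$$
h_{11}h_{21}h_{30}b_{20}^{p-2},\quad v_2h_{11}h_{21}h_{12}b_{20}^{p-2},\quad v_3b_{10}h_{11}h_{21}h_{12}b_{20}^{p-3},
$$
have weight less than $w_0$. The other three are
$$
v_2h_{21}b_{20}^{p-1},\quad v_3b_{10}h_{21}b_{20}^{p-2},\quad v_3h_{11}b_{20}^{p-1}.
$$
After multiplication by $\mu^{c_1}$, these have linearly independent images under $d_{2p}$. So no nonzero combination of them is the leading term of a cocycle, which completes the proof.
\end{proof}

\section{Realization on Spheres}\label{section3}

\subsection{Permanent cycles}
Spaces and spectra are $p$-local in the next two subsections, and $E_r$ now refers to the Adams--Novikov spectral sequence. Let $M$ be the mod~$p$ Moore spectrum. The spectrum $V(1)$ has a self-map inducing $v_2$~\cite{Smith}. Let $V_\rho$ be the cofiber of its $\rho$-th power, so that $BP_*V_\rho=L_\rho$. For $S^0$, $M$ and $V_\rho$, the differential $d_r$ vanishes unless $r\equiv1\pmod q$. Let $Z$ be the cofiber of $\beta_1^\rho$ on the sphere spectrum, and put
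$$
Y=V_\rho\wedge Z.
$$
The cells of $Y$ lie in dimensions from $0$ to $p^3/2$. We have $E_2(Y)=H^*(L_\rho)\{1,e\}$, where $e$ corresponds to the top cell of $Z$. The first differential is $d_{2\rho}(xe)=\pm\beta_1^\rho x$.

\begin{lem}\label{lem3.1}
There is a map $Y\wedge Y\to Y$ for which the induced pairing on $E_2$ sends $(ye)\otimes x$ to $\pm yxe$, for $x,y\in H^*(L_\rho)$.
\end{lem}
\begin{proof}
It suffices to find multiplications with two-sided unit on $V_\rho$ and on $Z$. The cells of $V_\rho$ above the bottom one have dimensions congruent to $1$, $2$ or $3$ modulo $q$. So the obstructions for $V_\rho$ lie in groups $\pi_n(V_\rho)$ with $n<p^3/2$ and $n\equiv1,\dots,5\pmod q$. An element of such a group has filtration $s\geq q-5$. But $H^{s,t}(L_\rho)=0$ for $t<(s-3)p/2$, so these groups vanish.

The top cell of $Z$ has odd dimension. Hence the symmetric summand of $Z\wedge Z$ is equivalent to $Z$, and the projection onto it is the required multiplication.
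\end{proof}

\begin{lem}\label{lem3.2}
The following classes are permanent cycles in $E_2(Y)$:
$$
v_2,\quad\beta_1,\quad w,\quad(v_2\beta_1)^{c_1}b,\quad(v_2\beta_1)^{c_1}A,\quad\beta_1^2k_0\kappa e.
$$
\end{lem}
\begin{proof}
For $x\in H^{s,t}(L_\rho)$, give $x$ the \emph{cone bidegree} $(s,t)$, and give $xe$ the cone bidegree $(s+2\rho-1,t+\rho p)$. The long exact sequence of the mapping cone shows that $E_{2\rho+1}(Y)$, graded in this way, is an associated graded group of $\calM^{*,*}$. By comparing stems, the target of a later differential on a class of cone bidegree $(s,t)$ has cone bidegree $(s+1+jq,t+j)$ with $j\geq1$.

The classes $v_2$ and $\beta_1$ come from $\pi_*V(1)$. For $w$, all targets vanish by \eqref{eq:line}. The class $\beta_1^2k_0\kappa e$ is a $d_{2\rho}$-cycle by Lemma~\ref{lem2.6}. Its cone bidegree has $s=2\rho+6$ and $t<p^3+1.2p^2$, so again all targets vanish by \eqref{eq:line}.

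The two remaining classes come from $E_{2p-1}(V_\rho)$, and hence survive to $E_{2p-1}(Y)$. Their differentials $d_{2p-1}$ are the images of $(v_2\beta_1)^{c_1}d_{2p-1}b$ and $(v_2\beta_1)^{c_1}d_{2p-1}A$. These images are zero by Proposition~\ref{prop2.8}. Subsequent targets have $j\geq2$ and vanish by \eqref{eq:line}.
\end{proof}

\subsection{Desuspension}
We use Serre's odd primary suspension theorem~\cite{Serre1}. If $m$ is odd, then a stable map to $S^m$ from a complex of dimension at most $m+(m+1)(p-1)-2$ is realized by a map of spaces. In particular $\alpha_1$ is defined on $S^3$, and $\beta_1$ is defined on $S^{2p-1}$.

\begin{lem}\label{lem3.3}
Let $X$ and $X'$ be finite spectra with cells in dimensions from $0$ to $p^3$. Let $f\colon\Sigma^aX\to X'$ be a map with $0\leq a\leq4p^4$. Then $\Sigma^{7p^3}f$ is realized, up to sign, by a map of spaces.
\end{lem}
\begin{proof}
Put $J=p^3$. By the Freudenthal theorem, $\Sigma^{2J}X$, $\Sigma^{2J}X'$ and $\Sigma^{3J}DX'$ are the suspension spectra of complexes $E$, $E'$ and $E^*$, and the duality map $S^{5J}\to E^*\wedge E'$ is a map of spaces. The adjoint $\Sigma^aE\wedge E^*\to S^{5J}$ of $f$ has source of dimension at most $a+6J$. By Serre's theorem it too is a map of spaces. The composite
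$$
\Sigma^{a+5J}E\to\Sigma^aE\wedge E^*\wedge E'\to\Sigma^{5J}E'
$$
is the required map.
\end{proof}

\begin{thm}\label{thm3.4}
There are constants $\epsilon>0$ and $K$ with the following property for all large $p$. Let $N,k,l,m,i$ be positive integers with
$$
0.92p\leq N\leq0.95p,\qquad l\geq i+K,\qquad K(l+m+i)\leq k\leq\epsilon p.
$$
Define
\begin{equation}\label{eq:stem}
\begin{split}
\nu={}&N(p^2-1)+k(p^2-p-1)+l(p^3-p-1)\\
&+m(p^4-p^3-1)+i(p^4-p).
\end{split}
\end{equation}
Then there is an element $\psi\in\pi_{2\nu+2p-1}(S^{2p-1})$ such that the stable class $\alpha_1\psi$ has nonzero image in $\pi_*(M)$.
\end{thm}
\begin{proof}
Put $j=N-(p-\rho)-c_0l$ and
$$
x=v_2^j\beta_1^{k-11}w^lb^{m-1}A^i\in H^*(L_p).
$$
If $K$ is large and $\epsilon$ is small, then $x$ is a product of the first five classes of Lemma~\ref{lem3.2}. By Lemma~\ref{lem3.1}, a homotopy class representing any one of them defines a self-map of $Y$. Start with a map $f_0$ from a sphere to $Y$ representing $\beta_1^2k_0\kappa e$. Compose it with the self-maps for the factors of $x$, ending with five copies of the self-map $f_w$ for $w$. Then project to the top cell of $Y$, and multiply by $\beta_1^7$. Call the resulting stable class $\psi$.

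Let $\partial\colon H^*(L_p)\to H^*(L)$ be the connecting homomorphism. The connecting homomorphism for $L_\rho$ sends the reduction of a class $y\in H^*(L_p)$ to $v_2^{p-\rho}\partial y$. By the geometric boundary theorem~\cite[2.3.4]{Ravenel}, $\psi$ is represented, up to sign, by
$$
\bar\psi=\beta_1^9\,\Delta(k_0W),\qquad W=v_2^{p-\rho}\,\partial(\kappa x).
$$
By \eqref{eq:kappa}, $W$ reduces to $v_2^{p-\rho}(bx-\kappa\,\delta x)$ in $H^*(L_p)$. Since $\kappa^2=0$, Lemma~\ref{lem2.7} gives
$$
\Theta\kappa\,\bar\psi=\pm2\,\Theta\kappa\,v_2^{N-c_0l}\beta_1^kw^lb^mA^i
$$
in $H^*(L_p)$. This is nonzero by Theorem~\ref{thm2.5}. The formula also shows that $\psi$ has stem $2\nu$ and that $\bar\psi$ has filtration $2(k+l+m)$. As $\Theta=\alpha_1k_0$, the class $\alpha_1\bar\psi$ is nonzero in $E_2(M)$. Its filtration is less than $2p-1$, so it is not a boundary. Thus $\alpha_1\psi$ is nonzero in $\pi_*(M)$.

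It remains to desuspend $\psi$. The class $\beta_1^7$ is realized by a map $S^a\to S^{2p-1}$ with $a$ odd and $a>13p^2$. The stem of $w$ is $2p^3+O(p^2)$. So the composite of $f_w^5$ with the projection to the top cell is a stable map $\Sigma^{a'}Y\to S^a$ with $a'>9p^3$, whose source has dimension less than $11p^3$. It is realized by a map of spaces, by Serre's theorem. Each of the remaining maps, including $f_0$, has degree at most $4p^4$, and its target is $Y$ suspended at least $a'$ times. So each is realized by Lemma~\ref{lem3.3}. The composite of these realizations is a desuspension of $\pm\psi$ to $S^{2p-1}$.
\end{proof}

The composite $\alpha_1\circ\Sigma\psi$ is defined on $S^3$ and is stably nonzero. This will take care of the odd stems on all spheres. For the even stems on spheres of dimension less than $2p-1$ we need unstable elements. The following lemma is a form of a classical calculation in the EHP sequence.

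\begin{lem}\label{lem3.5}
Let $1\leq r\leq p-2$, and let $\psi$ be as in Theorem~\ref{thm3.4}. Then $S^{2r+1}$ has a nonzero $p$-primary element in the stem $2\nu+(r+1)q-2$.
\end{lem}
\begin{proof}
For $u=2,4$, let $D_u$ be the $p$-th Snaith summand of $\Omega^u\Sigma^uS^{2r-1}$. The James--Hopf maps $j\colon\Omega^u\Sigma^uS^{2r-1}\to QD_u$ are compatible with the inclusions~\cite{CMT}. By~\cite[Part III]{CLM}, $D_2$ is stably a Moore spectrum with bottom class $\beta Q^r\iota$ in dimension $2rp-2$. Moreover, the first nonzero homology group of each of the pairs $(\Omega^4S^{2r+3},\Omega^2S^{2r+1})$ and $(D_4,D_2)$ is a copy of $\Z/p$ in dimension $2rp+q-2$. It corresponds to $\beta Q^{r+1}\iota$, and $j$ identifies the two groups.

Let $\omega\colon S^{2rp+q-3}\to\Omega^2S^{2r+1}$ be the boundary of a generator of the corresponding relative homotopy group. Then $j\omega$ is the attaching map of the cell $\beta Q^{r+1}\iota$ of $D_4$. The Nishida relations give $P^1_*\beta Q^{r+1}\iota=(r+1)\beta Q^r\iota\neq0$. So $j\omega$ is a nonzero multiple of $\alpha_1$ on the bottom cell of $D_2$.

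Since $2rp+q-3\geq2p-1$, we may compose $\omega$ with a suspension of $\psi$. The map $j$ sends the composite to a nonzero multiple of the image of $\alpha_1\psi$ in $\pi_*(M)$. Hence the composite is nonzero.
\end{proof}

\subsection{The choice of the prime}

\begin{lem}\label{lem3.6}
Let $0<\theta<1/2$ and $\lambda>1$. There is $c>0$ such that the following holds for all large $P$. Let $R$ be an integer with $\lambda^{-1}\leq R/P^5\leq\lambda$, and let $x_0,\dots,x_3\in[-3,3]$. Then for at least $cP/\log P$ primes $p\in(P,(1+\theta)P]$ there are integers $e_0,\dots,e_4$ with
$$
R=\sum_{j=0}^4e_jp^j,\qquad|e_j/p-x_j|<\theta\ \ (0\leq j\leq3),\qquad e_0+e_2+e_3\ \text{even}.
$$
\end{lem}
\begin{proof}
We first show that the points $(R/p,R/p^2,R/p^3,R/p^4)$ become equidistributed modulo $2$ as $P\to\infty$, uniformly in $R$. Fix a nonzero integer vector $(n_1,\dots,n_4)$ and put $f(x)=\frac R2\sum n_jx^{-j}$. By Weyl's criterion and the prime number theorem, it suffices to show that
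\begin{equation}\label{eq:sum}
\sum_{P<n\leq P'}\Lambda(n)\exp(2\pi if(n))=o(P)\qquad(P'\leq2P).
\end{equation}
Let $F=P^{5-j}$, where $j$ is least with $n_j\neq0$. Then $P\leq F\leq P^4$. For fixed $k$ and $x\asymp P$, the function $x^kf^{(k)}(x)$ has size $\asymp F$, and its derivative has constant sign and size $\asymp F/P$.

Suppose that a function $g$ satisfies $|g^{(k)}|\asymp F'T^{-k}$ for $2\leq k\leq14$ on an interval of length $O(T)$, where $T^{1/3}\ll F'\ll T^{12}$. Then the sum of $\exp(2\pi ig(n))$ over this interval is $O(T^{1-\eta})$ for an absolute $\eta>0$. This follows from van der Corput's derivative test~\cite[Theorem 5.13]{Titchmarsh}. One takes $k=2$ if $F'\leq T^{3/2}$, and otherwise chooses $k$ with $T^{-3/2}\leq F'T^{-k}\leq T^{-1/2}$.

Apply Vaughan's identity~\cite[\S13.4]{IK} to \eqref{eq:sum}, with both parameters equal to $P^{1/3}$. In the type~I sums the inner phase is $g(n)=f(mn)$, with $P^{1/3}\ll T\ll P$ and $F'=F$. In the type~II sums both variables lie between $P^{1/3}$ and $O(P^{2/3})$. After the Cauchy--Schwarz inequality, the off-diagonal terms have phase $g(n)=f(m_1n)-f(m_2n)$, with $n\asymp T$ and $m_1,m_2\asymp P/T$. For these $F'\asymp F|m_1-m_2|T/P$, which lies between constant multiples of $P^{1/3}$ and $P^4$. The estimate above applies in both cases, and the diagonal terms also save a power of $P$. This proves \eqref{eq:sum}.

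Hence, for a positive proportion of the primes in question, there are integers $R_1,\dots,R_4$ with $|R/p^{j+1}-x_j-R_{j+1}|<\theta/2$ for $0\leq j\leq3$, such that $R_1\equiv R\pmod2$ and $R_2,R_3,R_4$ are even. Put $R_0=R$, $e_j=R_j-pR_{j+1}$ for $j\leq3$, and $e_4=R_4$. Then $e_j/p=R/p^{j+1}-R_{j+1}+O(1/p)$, and $e_0+e_2+e_3\equiv R_0+R_1+R_2+R_4\equiv0\pmod2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1.2}]
At odd primes $\Omega S^{2r+2}\simeq S^{2r+1}\times\Omega S^{4r+3}$~\cite{Serre1}, and $\pi_n(S^2)=\pi_n(S^3)$ for $n\geq3$. So it is enough to consider the $n$-stem of $S^{2r+1}$ for $r\geq1$.

The number \eqref{eq:stem} equals $\sum_{j=0}^4 e_jp^j$, where
\begin{gather*}
e_0=-(N+k+l+m),\qquad e_1=-(k+l+i),\\
e_2=N+k,\qquad e_3=l-m,\qquad e_4=m+i.
\end{gather*}
This linear map is a bijection from $\Z^5$ onto the set of integer vectors with $e_0+e_2+e_3$ even. Put $\eta=\epsilon/100K$. The hypotheses of Theorem~\ref{thm3.4} hold for large $p$ whenever $(N,k,l,m,i)/p$ is close to $(0.93,\epsilon/2,3\eta,\eta,\eta)$. Let $(y_0,\dots,y_4)$ be the image of this vector, so that $y_4=2\eta$. Then there is $\theta>0$ with the following property. If $|e_j/p-y_j|<20\theta$ for all $j$ and $e_0+e_2+e_3$ is even, then Theorem~\ref{thm3.4} applies with $\nu=\sum e_jp^j$.

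Let $P=(n/4\eta)^{1/5}$. If $P-2<r<(1+\theta)P$, divide $P$ by $1+2\theta$. For large $n$ we then have $r\leq P-2$ or $r\geq(1+\theta)P$. We consider primes $p\in(P,(1+\theta)P]$, and there are three cases.
\begin{enumerate}
\item[1)] If $n$ is odd, we use $\alpha_1\circ\Sigma\psi$. This requires $\nu=(n+3)/2-p$.
\item[2)] If $n$ is even and $r\geq(1+\theta)P$, we use a suspension of $\psi$. This requires $\nu=n/2$.
\item[3)] If $n$ is even and $r\leq P-2$, we use Lemma~\ref{lem3.5}. This requires $\nu=n/2+r+2-(r+1)p$.
\end{enumerate}
In each case the requirement is $\nu=R-ap$, where the integers $R=n/2+O(P)$ and $0\leq a\leq P$ do not depend on $p$. Apply Lemma~\ref{lem3.6} to $R$, with $x_1=y_1+a/P$ and $x_j=y_j$ for $j=0,2,3$, and then subtract $a$ from $e_1$. We have $e_4/p=R/p^5+O(1/p)$, which is within $20\theta$ of $y_4$. So Theorem~\ref{thm3.4} applies for $\gg P/\log P$ primes, and the $n$-stem of $S^{2r+1}$ has $p$-torsion for each of them. This is assertion~1. The sum of elements of these distinct prime orders has order at least $\exp(cn^{1/5})$ for a suitable $c>0$, which is assertion~2.
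\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1.3}]
Choose a map $X\to BT$, with $T$ a torus, which induces an isomorphism $\pi_2(X)/\mathrm{torsion}\to\pi_2(BT)$. The associated $T$-bundle over $X$ is a simply connected finite complex with the same homotopy groups as $X$ above dimension $2$. It is not rationally trivial, for otherwise $X$ would have the rational cohomology of $BT$. So we may assume that $\pi_2(X)$ is finite.

Let $m\geq3$ be least with $\tilde H_m(X;\Q)\neq0$, and choose $f\colon S^m\to X$ which is nonzero on rational homology. By the Chern character, $f$ is surjective on reduced rational $K$-theory. Fix $u>\dim X$. If $m$ is odd, there is then a map $g\colon X\to U(u)$ such that $gf$ has infinite order in $\pi_mU(u)=\Z$. If $m$ is even, there is such a map $g\colon X\to BU(u)$.

For $p>u$, the group $U(u)$ is $p$-locally equivalent to $S^1\times S^3\times\dots\times S^{2u-1}$~\cite{Serre1}. For all large $p$, the class $gf$ is a $p$-local generator. Thus $S^m$ is a $p$-local retract of $X$ if $m$ is odd, and $S^{m-1}$ is a $p$-local retract of $\Omega X$ if $m$ is even. In both cases the sphere has dimension at least $3$. The primes in assertion~1 of Theorem~\ref{thm1.2} tend to infinity with $n$, so the result follows.
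\end{proof}

\begin{thebibliography}{99}

\bibitem{BHHM} M. Behrens, M. Hill, M. J. Hopkins and M. Mahowald, \textsl{Detecting exotic spheres in low dimensions using coker $J$}, arXiv:1708.06854.

\bibitem{Burklund} R. Burklund, with an appendix joint with A. Senger, \textsl{How big are the stable homotopy groups of spheres?}, arXiv:2203.00670.

\bibitem{CLM} F. R. Cohen, T. J. Lada and J. P. May, \textsl{The homology of iterated loop spaces}, Lecture Notes in Math. \textbf{533}, Springer (1976).

\bibitem{CMT} F. R. Cohen, J. P. May and L. R. Taylor, \textsl{Splitting of certain spaces $CX$}, Math. Proc. Cambridge Philos. Soc. \textbf{84} (1978), 465--496.

\bibitem{Curtis} E. B. Curtis, \textsl{Some nonzero homotopy groups of spheres}, Bull. Amer. Math. Soc. \textbf{75} (1969), 541--544.

\bibitem{Gray} B. Gray, \textsl{Unstable families related to the image of $J$}, Math. Proc. Cambridge Philos. Soc. \textbf{96} (1984), 95--113.

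\bibitem{IMW} S. O. Ivanov, R. Mikhailov and J. Wu, \textsl{On nontriviality of homotopy groups of spheres}, arXiv:1506.00952.

\bibitem{IK} H. Iwaniec and E. Kowalski, \textsl{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53} (2004).

\bibitem{Mahowald} M. Mahowald, \textsl{The image of $J$ in the EHP sequence}, Ann. of Math. \textbf{116} (1982), 65--112.

\bibitem{MRS} M. Mahowald, D. Ravenel and P. Shick, \textsl{The triple loop space approach to the telescope conjecture}, Contemp. Math. \textbf{271} (2001), 217--284.

\bibitem{MRSTT} K. Matom\"aki, M. Radziwi{\l}{\l}, X. Shao, T. Tao and J. Ter\"av\"ainen, \textsl{Singmaster's conjecture in the interior of Pascal's triangle}, Q. J. Math. \textbf{73} (2022), 1137--1177.

\bibitem{MN} C. A. McGibbon and J. A. Neisendorfer, \textsl{On the homotopy groups of a finite dimensional space}, Comment. Math. Helv. \textbf{59} (1984), 253--257.

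\bibitem{Mori} M. Mori, \textsl{Applications of secondary $e$-invariants to unstable homotopy groups of spheres}, Mem. Fac. Sci. Kyushu Univ. Ser. A \textbf{29} (1975), 59--87.

\bibitem{Ravenel} D. C. Ravenel, \textsl{Complex cobordism and stable homotopy groups of spheres}, 2nd ed., AMS Chelsea (2004).

\bibitem{Sander} J. W. Sander, \textsl{Prime power divisors of binomial coefficients}, J. Reine Angew. Math. \textbf{430} (1992), 1--20.

\bibitem{Serre1} J.-P. Serre, \textsl{Groupes d'homotopie et classes de groupes ab\'eliens}, Ann. of Math. \textbf{58} (1953), 258--294.

\bibitem{Serre2} J.-P. Serre, \textsl{Cohomologie modulo $2$ des complexes d'Eilenberg--MacLane}, Comment. Math. Helv. \textbf{27} (1953), 198--232.

\bibitem{Smith} L. Smith, \textsl{On realizing complex bordism modules}, Amer. J. Math. \textbf{92} (1970), 793--856.

\bibitem{Titchmarsh} E. C. Titchmarsh, \textsl{The theory of the Riemann zeta-function}, 2nd ed., Oxford Univ. Press (1986).

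\bibitem{Wu1} J. Wu, \textsl{Combinatorial descriptions of homotopy groups of certain spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{130} (2001), 489--513.

\bibitem{Wu2} J. Wu, \textsl{A braided simplicial group}, Proc. London Math. Soc. \textbf{84} (2002), 645--662.

\end{thebibliography}

\end{document}
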